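\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\D}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\tth}{\mathsf t}
\newcommand{\sT}{\mathsf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
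\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Existence of black brane shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every spacetime dimension at least four, the Einstein vacuum
equations with negative cosmological constant have stationary solutions with
flat conformal boundary that join two planar black branes of slightly
different temperatures. These are the duals of weak shock waves predicted by
Khlebnikov, Kruczenski and Michalogiorgakis. They are real analytic across the
event horizon, which has positive expansion everywhere and is nowhere a Killing
horizon. The proof carries the stationary macro--micro method of M\'etivier and
Zumbrun from relaxation systems over to general relativity. The equations are
quasilinear and of mixed type, but in suitable spaces of holomorphic functions
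they can be solved by a contraction.
\end{abstract}

\tableofcontents

%======================================================================
\section{Introduction}

We study traveling waves of the Einstein vacuum equations
\begin{equation}\label{einstein}
\Ric(g)=-d\,g
\end{equation}
in spacetime dimension $d+1\ge4$. The basic equilibria with flat conformal
boundary are the planar Schwarzschild--anti-de Sitter metrics, or
\emph{black branes},
\begin{equation}\label{brane}
g=\frac1{\zeta^2}\Big(\eta_{ab}\,\dd X^a\dd X^b+M\zeta^d(u_a\dd X^a)^2
+\frac{\dd\zeta^2}{1-M\zeta^d}\Big).
\end{equation}
Here $\eta$ is the Minkowski metric on $\RR^d$ and $u$ is a constant unit
timelike vector. The temperature is $\vartheta=dM^{1/d}/4\pi$. By a
\emph{black brane shock} we mean a solution of \eqref{einstein} with the same
flat boundary which is regular on and outside its future event horizon, is
stationary in a frame moving with the wave, and tends to two different metrics
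\eqref{brane} at the two ends of one boundary direction.

The existence of such solutions matters for two reasons. First, the
fluid/gravity correspondence \cite{BHMR,BLMMS} associates to each flow of a
viscous conformal fluid a formal series solution of \eqref{einstein}, in the
way that the Chapman--Enskog expansion does for the Boltzmann equation. Shocks
are the basic steady flows in which viscosity acts at leading order. Second,
the rigidity theorem of Hawking and its extensions \cite{H,HIW,MI} say that
the horizon of an analytic stationary black hole, if it is nondegenerate and
has compact sections, is a Killing horizon (see \cite{HLLZ} for recent work on
smooth asymptotically flat black holes). A shock produces entropy at a steady
rate, so its horizon, which is not compact, should violate this conclusion.

Fouxon and Oz \cite{FO} discussed the shock of the conformal fluid and its
formal gravitational dual. The closest earlier work is that of Khlebnikov,
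Kruczenski and Michalogiorgakis \cite{KKM1,KKM2}. For $d=4$ they computed the
dual metric of a weak shock to second order in the amplitude, and found its
horizon to be stationary and expanding. These computations are formal, and
Figueras and Wiseman \cite{FW} list the solutions as conjectured. Stationary
non-Killing horizons have been found numerically in \cite{FW,FMS}, where the
flow is driven by a curved boundary metric. Exact examples are known in three
dimensions \cite{FM}, where the curvature is constant, and as null
hypersurfaces of the static black string \cite{EM}. The rigorous constructions
of stationary black holes with negative cosmological constant in
\cite{ACD,CDK} reduce to elliptic problems and produce Killing horizons. We
know of no earlier existence proof for a black brane shock, or for any
stationary solution of \eqref{einstein} with $d\ge3$, flat boundary and a
non-Killing event horizon. The obstacle is that the stationary Killing field
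becomes spacelike outside the horizon. The equations are then neither elliptic
nor a well-posed evolution in the direction of propagation.

Our method comes from the work of M\'etivier and Zumbrun \cite{MZ} on
relaxation shocks, which builds on the macro--micro decomposition of Liu and
Yu \cite{LY}. They too face a traveling-wave equation that cannot be treated as
a dynamical system. They bound the microscopic variables and the derivatives of
the macroscopic ones by an energy estimate of Kawashima type. They recover the
macroscopic variables from the linearized Chapman--Enskog ODE, whose inverse
has size $\eps^{-1}$ for a shock of amplitude $\eps$. They then iterate about
the Navier--Stokes profile. We keep this scheme. The macroscopic variable is
the momentum density on the conformal boundary, and the microscopic variable is
the rest of the metric.

Two ingredients replace the energy estimate. At bounded frequencies we use a
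conserved flux, in the classical manner of mode stability arguments, and show
that on the horizon it is a perfect square. At high frequencies we let the
radial variable range over a thin complex domain. There the linearized system
gains two full derivatives, as if it were elliptic, so that we avoid the
Nash--Moser iteration used for quasilinear relaxation systems in \cite{MTZ}.
The idea that complex deformation can restore ellipticity is not new: see
Zerner \cite{Z}, Helffer and Sj\"ostrand \cite{HS} and, near a horizon,
Galkowski and Zworski \cite{GZ}. We prove the estimate by rescaling and
compactness, in the manner of \cite{Si}.

The main result is the existence of black brane shocks of every sufficiently
small amplitude, for all $d\ge3$, together with a description of their
horizons. The gauge and the approximate solution are set up in
Sections~\ref{model} and~\ref{CE}, and the theorems are stated in
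Section~\ref{results}. The proofs do not rely on any result of the works just
cited.

%======================================================================
\section{Model, gauge, and the reduced system}\label{model}

Throughout we write
\[
n=d-1\ge2,\qquad s=n^{-1/2},\qquad c=\frac{2(n-1)}n,\qquad f(z)=1-z^d .
\]
The number $s$ is the speed of sound of the conformal fluid. We use an ingoing
null gauge, as in numerical work \cite{CY}:
\begin{equation}\label{ansatz}
g=z^{-2}\bar g,\qquad
\bar g=-F\dd v^2-2\dd v\,\dd z+e^{2a}(\dd\xi-U\dd v)^2+e^{2b}|\dd y|^2 .
\end{equation}
Here $y\in\RR^{n-1}$, and $F,U,a,b$ depend only on $x=\xi-sv$ and $z>0$. Thus
$T=\D_v+s\D_\xi$ is a Killing field. The brane at rest with $M=1$ is $F=f$,
$U=a=b=0$, and its horizon is $z=1$. We take as unknowns
\[
\sigma=a+(n-1)b,\qquad \psi=a-b,\qquad \phi=F-f,
\]
\[
w=(\sigma,U,\psi,\phi)=z^d\omega,\qquad \omega=(\omega_1,\dots,\omega_4).
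\]

Equation \eqref{einstein} is equivalent to the vanishing of
$E=\Ric(g)-\frac12R(g)g-\frac{nd}2g$. Bars will refer to $\bar g$. Since
$\bar g^{zz}=F$, the formula for a conformal change gives
\begin{equation}\label{conformal}
E=\overline{\Ric}-\tfrac12\bar R\,\bar g
+\frac nz\big(\bar\nabla^2z-(\bar\Box z)\bar g\big)
-\frac{nd}{2z^2}(1-F)\,\bar g .
\end{equation}
Let $e_1=e^{-a}\D_\xi$ and $e_2=e^{-b}\D_{y_1}$. The \emph{reduced system} is
$\cE=0$, where
\begin{equation}\label{reduced}
\begin{aligned}
\cE_1&=-E(\D_z,\D_z),&\quad \cE_3&=E(e_2,e_2)-E(e_1,e_1),\\
\cE_2&=2E(\D_z,\D_\xi),&\quad
\cE_4&=\tfrac2n\big(E(e_1,e_1)+(n-1)E(e_2,e_2)\big).
\end{aligned}
\end{equation}
We shall need its linear part, one quadratic coefficient, and the general
shape of the remaining terms. Put $D=-i\D_x$ and
\[
J\omega=\big(z^{j+l}\D_x^j\D_z^l\omega\big)_{j+l\le2},\qquad
\be=(0,1,0,-ds).
\]

\begin{lem}\label{structure}
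We have
\begin{equation}\label{maineq}
z^{-n}\cE=L(D)\omega+\cN(z,J\omega),\qquad
L(k)\omega=z^{-n}\cL(k)(z^d\omega),
\end{equation}
where, with $'=\D_z$ and $P=z^n\D_zz^{-n}f\D_z+isk(2\D_z-\frac nz)$,
\begin{equation}\label{linw}
\begin{aligned}
\cL_1w&=\sigma'',\\
\cL_2w&=z^n(z^{-n}U')'+ikc(\psi-\sigma)',\\
\cL_3w&=P\psi-ik\big(U'-\tfrac nzU\big)+(c-1)k^2(\psi-\sigma),\\
\cL_4w&=z^n(z^{-n}\phi)''
+c\Big(P\sigma-ik\big(U'-\tfrac nzU\big)+(c-1)k^2(\psi-\sigma)\Big).
\end{aligned}
\end{equation}
The function $\cN(z,J)$ is entire, has real Taylor coefficients, and vanishes
to second order at $J=0$. Its part $Q(J,J)$ of degree two in $J$ satisfies
$Q_3(J\be,J\be)=\frac12d^2z^n$.
\end{lem}

\begin{proof}
The inverse of $\bar g$ is a polynomial in $F,U,e^{-2a},e^{-2b}$. By
\eqref{conformal}, $z^2E$ is therefore an entire function of
$(\sigma,U,\psi,F-1)=z^d(\omega-(0,0,0,1))$ and of its derivatives of order at
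most two along $z\D_z$ and $z\D_x$. Hence $z^2\cE=\Psi(z^d,z^dJ\omega)$ with
$\Psi$ entire, and $\Psi(\cdot,0)=0$ because the brane is a solution. The
terms of degree at least two in $J\omega$ contain the factor $z^{2d}$, so they
remain entire after division by $z^{d+1}$.

Let $N=\bar\nabla z=F\D_z-\D_v-U\D_\xi$. The Hessian $\bar\nabla^2z$ is half
the Lie derivative of $\bar g$ along $N$, which gives
\begin{gather*}
\bar\nabla^2z(\D_z,\D_z)=0,\qquad
\bar\nabla^2z(\D_z,\D_\xi)=-\tfrac12e^{2a}U_z,\qquad
\bar\Box z=F_z+N\sigma-U_\xi,\\
\bar\nabla^2z(e_1,e_1)=Na-U_\xi,\qquad \bar\nabla^2z(e_2,e_2)=Nb .
\end{gather*}
At $w=0$ the metric $\bar g$ is the product of a flat metric with
$-f\dd v^2-2\dd v\,\dd z$, whose wave operator is
$\Box_0=\D_zf\D_z-2\D_v\D_z$. The usual formula for the variation of the Ricci
tensor gives, to first order in $w$,
\begin{align*}
\overline{\Ric}(\D_z,\D_z)&=-\sigma_{zz},\\
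2\,\overline{\Ric}(\D_z,\D_\xi)&=U_{zz}+2(a-\sigma)_{z\xi},\\
\overline{\Ric}(e_1,e_1)&=-\Box_0a+U_{z\xi}+(a-\sigma)_{\xi\xi},\\
\overline{\Ric}(e_2,e_2)&=-\Box_0b-b_{\xi\xi},\\
\bar R&=-F_{zz}+2U_{z\xi}-2\Box_0\sigma+2(a-\sigma)_{\xi\xi}.
\end{align*}
Insert these in \eqref{conformal}, use $b=(\sigma-\psi)/n$ and
$2(a-\sigma)=c(\psi-\sigma)$, and replace $\D_\xi$ by $ik$ and $\D_v$ by
$-isk$. The result is \eqref{linw}.

Finally, let $a=b=0$ and let $U,F$ depend on $z$ alone. Then $\bar g$ is a
Kaluza--Klein metric with connection form $\dd\xi-U\dd v$, so
$\overline{\Ric}(e_1,e_1)=-\frac12U_z^2$ and $\overline{\Ric}(e_2,e_2)=0$.
Hence $\cE_3=\frac12U_z^2$ exactly, which gives the value of $Q_3$.
\end{proof}

In terms of $\omega$, with $\Theta=z\D_z+d$, the operator is
\begin{equation}\label{linomega}
\begin{aligned}
L_1\omega&=z^{-n}(z^d\omega_1)'',&\qquad
L_3\omega&=\mathsf P\omega_3+\mathsf B\omega,\\
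L_2\omega&=(\Theta\omega_2)'+ikc\,\Theta(\omega_3-\omega_1),&
L_4\omega&=(z\omega_4)''+c(\mathsf P\omega_1+\mathsf B\omega),
\end{aligned}
\end{equation}
where
\[
\mathsf Pu=(f\Theta u)'+isk\big(2zu'+(n+2)u\big),\qquad
\mathsf B\omega=-ik(z\omega_2)'+(c-1)k^2z(\omega_3-\omega_1).
\]
Let $L^0$ be the operator obtained by setting $k=0$ and $f=1$. Suppose that
$L^0\omega=h$, that $\omega'$ and $h$ are bounded near $0$, and that
$\omega_1(0)=0$. Integrating from $0$, we obtain
\begin{equation}\label{fuchs}
\omega_j'(z)=\int_0^1t^d\,\tilde h_j(tz)\,\dd t\quad(j\le3),\qquad
\omega_4'(z)=\int_0^1t\,(h_4-c\tilde h_1)(tz)\,\dd t ,
\end{equation}
where $\tilde h_1=(\Theta\omega_1)'=h_1-n\int_0^1t^nh_1(tz)\dd t$,
$\tilde h_2=h_2$ and $\tilde h_3=h_3$.

We impose the boundary condition
\begin{equation}\label{bc}
\omega(x,0)=p(x)\,\be+(0,0,\tau,0),
\end{equation}
with $\tau$ a given constant and $p$ an unknown function. Let the indices
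$a,b$ run over $v,\xi,y$. Then
$\bar g_{ab}=\eta_{ab}+z^d\gamma_{ab}+O(z^{d+1})$, and $m:=\gamma_{vv}=1+dsp$.
The boundary stress tensor \cite{HSS} is $\sT_{ab}=d\gamma_{ab}+m\eta_{ab}$,
that is,
\begin{equation}\label{stress}
\sT_{vv}=nm,\qquad \sT_{v\xi}=-dp,\qquad \sT_{\xi\xi}=m+dc\tau,\qquad
\sT_{y_iy_i}=m-\tfrac{2d}n\tau .
\end{equation}
Since $ns^2=1$, we have $\D^b\sT_{ab}=\D_x(s\sT_{av}+\sT_{a\xi})=0$. Thus
\eqref{bc} is the integrated form of the conservation laws. The next lemma is
a version of an argument of Bondi, van der Burg and Metzner \cite{BBM}.

\begin{lem}\label{constraints}
Let $\omega$ be real and smooth on $\RR\times[0,z_1)$, and suppose that it
satisfies $\cE=0$ and \eqref{bc}. Then $g$ satisfies \eqref{einstein} for
$0<z<z_1$.
\end{lem}

\begin{proof}
By \eqref{reduced} and the $O(n-1)$ symmetry, $E$ vanishes on pairs of vectors
tangent to the hypersurfaces $v=\text{const}$. Move indices with $g$. Since
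$\nabla v$ is parallel to $\D_z$, we have
$E^{\mu\nu}=\delta^\mu_zZ^\nu+Z^\mu\delta^\nu_z$ for a vector field $Z$ with no
$y$ components. Also $g_{z\nu}=-z^{-2}\delta^v_\nu$, so that
\[
E^\mu{}_\nu=\delta^\mu_zZ_\nu-z^{-2}Z^\mu\delta^v_\nu,\qquad
\tfrac12E^{\alpha\beta}\D_\nu g_{\alpha\beta}=-\tfrac2zZ_z\delta^z_\nu .
\]
The volume density is $z^{-d-1}e^\sigma$. The $z$ and $\xi$ components of the
Bianchi identity $\nabla_\mu E^\mu{}_\nu=0$ therefore say that
$z^{-n}e^\sigma E^z{}_z$ and $z^{-d-1}e^\sigma E^z{}_\xi$ are independent of
$z$. If both vanish, then $Z$ is parallel to $\D_z$, and the $v$ component says
that $z^{-d-1}e^\sigma E^z{}_v=-2z^{-d-3}e^\sigma Z^z$ is independent of $z$.
Now $E^z{}_z=O(z^d)$ by \eqref{conformal}. So it is enough to show that
$E^z{}_a=O(z^{d+2})$ as $z\to0$.

By \eqref{conformal},
$E^z{}_a=z^2\big(\overline{\Ric}(N,\D_a)+\frac n{2z}\D_aF\big)$. In the metric
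$\bar g$, the level sets of $z$ have second fundamental form
$\frac d2z^n\gamma_{ab}+O(z^d)$, and $\eta^{ab}\gamma_{ab}=-m$. The Codazzi
equation and $F=1-mz^d+O(z^{d+1})$ give
\[
E^z{}_a=z^{d+1}\Big(\frac d2(\D^b\gamma_{ab}+\D_am)-\frac n2\D_am\Big)
+O(z^{d+2})=\tfrac12z^{d+1}\D^b\sT_{ab}+O(z^{d+2}).
\]
We saw above that $\D^b\sT_{ab}=0$.
\end{proof}

%======================================================================
\section{Chapman--Enskog approximation}\label{CE}

We first write the end states in the gauge \eqref{ansatz}.

\begin{prop}\label{ends}
For small real $\mu$ there is a solution $\omega^\mu(z)$ of $\cE=0$ and
\eqref{bc}, independent of $x$, with $\tau=\mu^2/2$. It is holomorphic for
$|z|<2$, and
\begin{equation}\label{endexp}
\omega^\mu=\mu\,\be+O(\mu^2)
\end{equation}
uniformly there. Its metric is the brane \eqref{brane} with
$M=1+ds\mu+O(\mu^2)$, boosted in the $\xi$ direction with rapidity $\beta$,
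where $\sqrt M\sinh\beta=\mu$.
\end{prop}

\begin{proof}
In \eqref{brane} take $u_a\dd X^a=-\cosh\beta\,\dd X^0+\sinh\beta\,\dd X^1$.
Put
\[
A=1+\mu^2\zeta^d,\qquad p=\mu\sqrt{M+\mu^2},\qquad U=p\,\zeta^d/A .
\]
Define $v$ and $\xi$ by
$\dd X^0-\dd v=\sqrt A\,\dd\zeta/(1-M\zeta^d)$ and
$\dd X^1-\dd\xi=U(\dd X^0-\dd v)$. Then
\[
\zeta^2g=-\frac{1-M\zeta^d}A\,\dd v^2-\frac2{\sqrt A}\,\dd v\,\dd\zeta
+A(\dd\xi-U\dd v)^2+|\dd y|^2 .
\]
Now let
\[
\frac1z=\frac1\zeta+\int_0^\zeta\big(1-A(t)^{-1/2}\big)\frac{\dd t}{t^2},
\qquad\text{so that}\qquad
\frac z\zeta=1-\frac{\mu^2}{2n}\zeta^d+O(\mu^4\zeta^{2d}).
\]
For small $\mu$ this is a holomorphic change of variable on $|\zeta|<3$, close
to the identity. It brings the metric to the form \eqref{ansatz}, with
\[
e^{b}=\frac z\zeta,\qquad e^{2\psi}=A,\qquad
F=\frac{z^2}{\zeta^2}\,\frac{1-M\zeta^d}A .
\]
Hence $\omega(0)=(0,\,p,\,\mu^2/2,\,1-M-\frac dn\mu^2)$, and \eqref{bc} holds
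if
\[
M+\tfrac dn\mu^2=1+ds\mu\sqrt{M+\mu^2}.
\]
The implicit function theorem gives an analytic solution
$M=1+ds\mu+O(\mu^2)$, and \eqref{endexp} follows.
\end{proof}

The branes $\omega^\mu$ and $\omega^{-\mu}$ have the same $\tau$, so by
\eqref{stress} they satisfy the Rankine--Hugoniot conditions with speed $s$.
Given $\eps>0$, we set
\[
\omega_\pm=\omega^{\mp2\eps/d},\qquad \tau=2\eps^2/d^2 .
\]

To find the profile between them, define
\[
\ell h=-\int_0^1h_3(z)\,\dd z,\qquad \bh=(0,0,-1,-c).
\]
From \eqref{linomega}, Lemma~\ref{structure} and $f(1)=0$, we get
\begin{equation}\label{CEid}
L(k)\be=ik\,\bh,\qquad \ell\bh=1,\qquad \ell L(0)\omega=d\,\omega_3(0),\qquad
\ell Q(J\be,J\be)=-\frac d2 .
\end{equation}
Suppose formally that $\omega=p(x)\be+O(\eps^2)$, with $p=O(\eps)$ and
$\D_x=O(\eps)$. Applying $\ell$ to \eqref{maineq} and dropping terms of order
$\eps^3$, we find the viscous profile equation
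\begin{equation}\label{NS}
\D_xp=\frac d2\,p^2-d\tau .
\end{equation}
It is solved by $p_{NS}=-\frac{2\eps}d\tth$, where $\tth(x)=\tanh(\eps x)$.
Accordingly, our approximate solution is
\begin{equation}\label{approx}
\omega_{NS}=\frac{\omega_++\omega_-}2+\tth\,\frac{\omega_+-\omega_-}2
=p_{NS}\,\be+O(\eps^2).
\end{equation}
It satisfies \eqref{bc} exactly and has the correct limits at $x=\pm\infty$.

%======================================================================
\section{Statement of the main theorem}\label{results}

\begin{theo}\label{main}
Let $d\ge3$. There are $r,\eps_0,C>0$ such that the following holds for
$0<\eps\le\eps_0$. There is a real analytic function $\omega$ on
$\RR\times(0,1+r)$, which is $C^\infty$ up to $z=0$ and satisfies \eqref{bc}
with $\tau=2\eps^2/d^2$, such that the metric \eqref{ansatz} solves
$\Ric(g)=-d\,g$. Moreover,
\begin{equation}\label{finalbds}
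\big|\D_x^j\D_z^l(\omega-\omega_{NS})\big|\le C\eps^{2+j}e^{-\eps|x|/2},
\qquad j,l\in\{0,1\}.
\end{equation}
In particular, the conformal boundary is Minkowski space, the Killing field
$T$ is timelike near it, and $g$ tends exponentially as $x\to\pm\infty$ to two
black branes whose temperatures satisfy
\[
\vartheta_-/\vartheta_+=1+4s\eps/d+O(\eps^2).
\]
\end{theo}

We orient time so that $\D_z$ is future directed. The event horizon is the
boundary of the past of the conformal boundary $\{z=0\}$.

\begin{theo}\label{horizon}
For small $\eps$, the event horizon of the metric of Theorem~\ref{main} is a
real analytic null hypersurface $\cH=\{z=H(x)\}$, with $H=1+O(\eps)$. It is
invariant under $T$. Its expansion is strictly positive at every point, and its
shear vanishes only for a discrete set of values of $x$. No open part of $\cH$
is a Killing horizon, even for a locally defined Killing field.
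\end{theo}

\begin{rem}
Dilating all the coordinates multiplies both temperatures by the same factor.
So a black brane shock exists for every pair $\vartheta_->\vartheta_+>0$ whose
ratio is close enough to $1$.
\end{rem}

\begin{rem}
By \eqref{stress}, \eqref{NS} and \eqref{finalbds}, the exact solution
satisfies
\[
\sT_{\xi\xi}-\sT_{y_1y_1}=d\,p^2-2\,\D_xp+O(\eps^3).
\]
This is the Navier--Stokes law with shear viscosity $1$. In the same units the
entropy density is $4\pi$, in agreement with the ratio found in \cite{PSS}.
\end{rem}

\begin{rem}
The theorems concern weak shocks only. We make no claim about strong shocks,
or about uniqueness or stability.
\end{rem}

%======================================================================
\section{Outline of the proof}\label{outline}

\subsection{Function spaces}

For small $r>0$, let $\Omega\subset\CC$ be the interior of the convex hull of
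the point $0$ and the two discs $|z-dr|\le r$ and $|z-1|\le r$. It meets the
real axis in $(0,1+r)$, and its boundary is $C^1$ away from $0$. It is
contained in the sector
\[
\Sigma=\{|\arg z|<\varphi\},\qquad \varphi=\arcsin(1/d)\le\pi/(2d),
\]
and coincides with $\Sigma$ near $0$. The only zero of $f$ in
$\overline\Omega$ is $z=1$. The numbers $r,\delta\in(0,\frac12)$ will be fixed
in Lemma~\ref{nonchar}, independently of $\eps$.

Let $Y$ be the space of bounded holomorphic functions on $\Omega$. We use the
same letter for vector-valued functions. On $Y$ we use the family of equivalent
norms
\[
|h|_k=\sup_{z\in\Omega}e^{\delta|k|(2-\re z)}|h(z)|,\qquad k\in\RR .
\]
Let $\langle k\rangle=1+|k|$. Let $X$ be the space of holomorphic maps
$\omega:\Omega\to\CC^4$ for which
\[
[\omega]_k=\langle k\rangle|\omega|_k+|\omega'|_k
+\langle k\rangle^2|z\omega|_k+\langle k\rangle|z\omega'|_k+|z\omega''|_k
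\]
is finite and $\omega_1(0)=0$. Elements of $X$ are Lipschitz, so $\omega(0)$
makes sense. The homogeneous form of \eqref{bc} defines the subspace
\[
X_0=\{\omega\in X:\ \omega(0)\in\CC\be\}=\CC\be\oplus X_{\rm mic},
\qquad X_{\rm mic}=\{\omega\in X:\ \omega(0)=0\}.
\]
This splitting is our macro--micro decomposition.

Clearly $|h\tilde h|_{k+k'}\le|h|_k|\tilde h|_{k'}$. Replacing $k$ by $k+k'$
changes either norm by a factor at most $Ce^{C|k'|}$. The weight decreases
along rays from $0$, so $|\omega_1/z|_k\le|\omega_1'|_k$. Hence, by
\eqref{linomega}, for real $k$ and $-1\le t\le1$,
\begin{equation}\label{Lbounds}
\begin{gathered}
|L(k+it)\omega|_k+|J(k+it)\omega|_k\le C[\omega]_k,\\
|L(k+it)\omega-L(k)\omega|_k\le C|t|\,[\omega]_k ,
\end{gathered}
\end{equation}
where $J(k)$ is the symbol of $J$.

Now let $B$ be $X$, $X_0$, $Y$ or $\CC$, and write $\|\cdot\|_k$ for its family
of norms (on $\CC$, the modulus). Let $\cA(B)$ consist of the functions
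$u(x)=\int e^{ikx}\hat u(k)\,\dd k$, with $\hat u$ strongly measurable and
\[
\|u\|_\cA^2=\eps\int(1+|k|/\eps)^4\,\|\hat u(k)\|_k^2\,\dd k<\infty .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{sob}
\int(1+|k|/\eps)\,\|\hat u(k)\|_k\,\dd k\le C\|u\|_\cA .
\end{equation}
Decaying functions and fronts form the Banach spaces
\begin{align*}
\cD(B)&=\{u:\ e^{\pm\eps x/2}u\in\cA(B)\},&
\|u\|&=\textstyle\sum_\pm\|e^{\pm\eps x/2}u\|_\cA,\\
\cF(B)&=B\oplus\tth B\oplus\cD(B),&
\|b_0+\tth b_1+u\|&=\|b_0\|_0+\|b_1\|_0+\|u\| .
\end{align*}
An element of $\cF(B)$ lies in $\cD(B)$ exactly when its limits at $\pm\infty$
vanish. The norm of $\cD(\CC)$ is equivalent, uniformly in $\eps$, to
\begin{equation}\label{H2}
\eps^{1/2}\sum_{j\le2}\eps^{-j}\big\|e^{\eps|x|/2}\D_x^ju\big\|_{L^2},
\end{equation}
which is the type of norm used in \cite{MZ}. From now on all constants are
independent of small $\eps$.

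\begin{lem}\label{calculus}
{\rm(i)} Multiplication by $\tth$ is bounded on $\cD(B)$. The space $\cF(Y)$ is
a Banach algebra, and $\cD(Y)$ is an ideal in it.

{\rm(ii)} Let $\fm(k):B\to B'$ be holomorphic in a fixed strip $|\im k|<k_1$,
with $\|\fm(k)b\|_{\re k}\le C\|b\|_{\re k}$. Then $\fm(D)$ is bounded from
$\cD(B)$ to $\cD(B')$.

{\rm(iii)} $L(D)$ and $J$ are bounded from $\cF(X)$ to $\cF(Y)$.
\end{lem}

\begin{proof}
(i) By Young's inequality and \eqref{sob}, $\cA(Y)$ is an algebra. Let $V$ be a
function whose Fourier transform decays exponentially. For small $\eps$,
multiplication by $V(\eps x)$ is bounded from $B$ to $\cA(B)$ and from $\cA(B)$
to itself, because the factor $e^{C|k'|}$ above is absorbed by this decay. We
apply this to the identities
\begin{gather*}
u=\tfrac12\sech(\eps x/2)\big(e^{\eps x/2}u+e^{-\eps x/2}u\big),\\
e^{\pm\eps x/2}\,\tth=\pm e^{\pm\eps x/2}\mp\sech(\eps x)\,e^{\mp\eps x/2}.
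\end{gather*}
The first shows that $\cD(B)\subset\cA(B)$, so $\cD(Y)$ is an algebra. The
second shows that $\tth$ acts on $\cD(B)$. Finally
$\|(1-\tth^2)b\|\le C\|b\|_0$ in $\cD(B)$ for $b\in B$, and (i) follows.

(ii) Let $\hat u_\pm$ be the transforms of $e^{\pm\eps x/2}u$, and define
\[
\fm(D)u=e^{\mp\eps x/2}\int e^{ikx}\,\fm(k\pm i\eps/2)\,\hat u_\pm(k)\,\dd k .
\]
The bound is immediate once we know that both signs give the same function.
Replace $\fm(k)$ by $e^{-tk^2}\fm(k)$ with $t>0$. A shift of contour shows that
this is the transform of an operator-valued kernel of size
$O(e^{-k_1|x|/2})$, and that both expressions equal the convolution of this
kernel with $u$. Now let $t\to0$, using \eqref{sob} and dominated convergence.

(iii) This follows from \eqref{Lbounds}, (i), (ii) and
$\D_x\tth=\eps(1-\tth^2)$.
\end{proof}

In particular the power series of $\cN$ converges in $\cF(Y)$. The map
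$J\mapsto\cN(z,J)$ is thus holomorphic on this algebra, with bounds on bounded
sets that are uniform in $\eps$. From now on we omit the argument $z$.

\subsection{Nonlinear perturbation equations}

\begin{lem}\label{residual}
The residual $\cR=L(D)\omega_{NS}+\cN(J\omega_{NS})$ lies in $\cD(Y)$, and
\[
\|\cR\|\le C\eps^2,\qquad \|\ell\cR\|\le C\eps^3 .
\]
\end{lem}

\begin{proof}
The limits of $\cR\in\cF(Y)$ vanish, because $\omega_\pm$ are exact solutions.
Write \eqref{approx} as $\omega_{NS}=\omega^{(0)}+\tth\,\omega^{(1)}$. By
\eqref{endexp}, $\omega^{(0)}=O(\eps^2)$ and
$\omega^{(1)}=-\frac{2\eps}d\be+O(\eps^2)$ in $X$. Each derivative of $\tth$
gives a factor $\eps$. So, in $\cF(Y)$, we have
$J\omega_{NS}=p_{NS}J\be+O(\eps^2)$ and
\[
\cR=L(0)\omega^{(0)}+\tth\,L(0)\omega^{(1)}+(\D_xp_{NS})\,\bh
+p_{NS}^2\,Q(J\be,J\be)+O(\eps^3).
\]
Every term is $O(\eps^2)$, since $L(0)\be=0$. Also $\omega^{(0)}_3(0)=\tau$ and
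$\omega^{(1)}_3(0)=0$. By \eqref{CEid} and \eqref{NS},
\[
\ell\cR=d\tau+\D_xp_{NS}-\tfrac d2p_{NS}^2+O(\eps^3)=O(\eps^3).\qedhere
\]
\end{proof}

We look for $\omega=\omega_{NS}+\varpi$ with $\varpi\in\cD(X_0)$. Then
\eqref{bc} holds automatically, and the reduced system becomes
\begin{equation}\label{pert}
L(D)\varpi=G(\varpi):=-\cR-\cN(J\omega_{NS}+J\varpi)+\cN(J\omega_{NS}).
\end{equation}
Note that $G(\varpi)\in\cD(Y)$.

\subsection{Fixed-point iteration scheme}

The linear theory consists of two statements. The first inverts $L$ up to a
scalar, with no loss of derivatives and no loss in $\eps$.

\begin{prop}\label{micro}
There are $k_1,C>0$ and operators $R(k):Y\to X_0$, holomorphic in
$|\im k|<k_1$, such that
\[
[R(k)h]_{\re k}\le C|h|_{\re k},\qquad
L(k)R(k)h=h-e^{-k^2}(\ell h)\,\bh .
\]
For real $k\ne0$, the operator $L(k):X_0\to Y$ is invertible, so this identity
determines $R(k)$.
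\end{prop}

The second inverts the linearization of \eqref{NS}, with the loss of a factor
$\eps$. For scalar functions, put
$\|\alpha\|_*=\|\alpha\|+\eps^{-1}\|\D_x\alpha\|$, the norms on the right being
those of $\cD(\CC)$.

\begin{prop}\label{macro}
For $h\in\cD(\CC)$, the solution $\alpha=\cI h$ of
\[
\D_x\alpha+2\eps\tth\,\alpha=h,\qquad \alpha(0)=0,
\]
satisfies $\|\alpha\|_*\le C\eps^{-1}\|h\|$.
\end{prop}

These are proved in Sections~\ref{energy}--\ref{existence}. Let $S=e^{-D^2}$.
We seek $\varpi$ in the form
\[
\varpi=(S\alpha)\,\be+\rho,\qquad \|\alpha\|_*<\infty,\quad\rho\in\cD(X_0).
\]
Suppose that $\rho=R(D)G$ and $\D_x\alpha=\ell G$, where $G=G(\varpi)$. By
\eqref{CEid} and Proposition~\ref{micro},
\[
L(D)\varpi=(S\D_x\alpha)\,\bh+G-(S\ell G)\,\bh=G .
\]
So \eqref{pert} is solved by any fixed point of
\begin{equation}\label{Tdef}
\cT(\alpha,\rho)=\Big(\cI\big(\ell G+2\eps\tth\,\alpha\big),\ R(D)G\Big).
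\end{equation}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
The Gaussian $e^{-k^2}$ dominates the weights in our norms, so
Lemma~\ref{calculus}(ii) gives
\begin{equation}\label{Sbounds}
\begin{gathered}
\|(S\alpha)\be\|\le C\|\alpha\|,\\
\big\|J\big((S\alpha)\be\big)-(S\alpha)J\be\big\|+\|S\alpha-\alpha\|
\le C\|\D_x\alpha\|\le C\eps\|\alpha\|_* .
\end{gathered}
\end{equation}
Let $\|\alpha\|_*+\|\rho\|\le\eps^{3/2}$. Then
$J\omega=p_{NS}J\be+O(\eps^{3/2})$ in $\cF(Y)$. The variation of $G$ in a
direction $\dot\varpi=(S\dot\alpha)\be+\dot\rho$ is therefore
\[
\dot G=-2p_{NS}\,Q(J\be,J\dot\varpi)+O(\eps^{3/2})\|\dot\varpi\|
\quad\text{in }\cD(Y).
\]
By \eqref{CEid}, $-2p_{NS}\,\ell Q(J\be,J\be)=d\,p_{NS}=-2\eps\tth$. Together
with \eqref{Sbounds}, this gives
\[
\|\dot G\|\le C\eps\big(\|\dot\alpha\|_*+\|\dot\rho\|\big),\qquad
\|\ell\dot G+2\eps\tth\,\dot\alpha\|
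\le C\eps^{3/2}\|\dot\alpha\|_*+C\eps\|\dot\rho\| .
\]
By Propositions~\ref{micro} and~\ref{macro}, there is $C_0\ge1$ such that the
variations of the two components of $\cT$ satisfy
\[
\|\dot\cT_1\|_*\le C_0\eps^{1/2}\|\dot\alpha\|_*+C_0\|\dot\rho\|,\qquad
\|\dot\cT_2\|\le C_0\eps\big(\|\dot\alpha\|_*+\|\dot\rho\|\big).
\]
Use the norm $\|\alpha\|_*+4C_0\|\rho\|$. For small $\eps$, the map $\cT$ has
Lipschitz constant at most $\frac12$ on the ball of radius $\eps^{3/2}$. By
Lemma~\ref{residual}, $\cT(0)=O(\eps^2)$. Hence $\cT$ has a unique fixed point
in this ball, and
\begin{equation}\label{varpibd}
\|\varpi\|_{\cD(X)}\le C\eps^2 .
\end{equation}
The equations have real coefficients, so $\cT$ commutes with the conjugation
$\alpha\mapsto\bar\alpha$, $\rho(x,z)\mapsto\overline{\rho(x,\bar z)}$. By
uniqueness, $\omega$ is real for real $x$ and $z$.

The bounds \eqref{finalbds} follow from \eqref{varpibd} and \eqref{sob}. Since
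$2-\re z>\frac12$ on $\Omega$, these also show that
\begin{equation}\label{holo}
\omega\ \text{is holomorphic and $O(\eps)$ on }
\{|\im x|<\delta/2\}\times\Omega ,
\end{equation}
and that $\D_z\omega$ is bounded there.

It remains to prove smoothness at $z=0$. By \eqref{maineq} and
\eqref{linomega}, $L^0\omega$ is an entire function of $z$, $J\omega$ and
$\D_xJ\omega$. Consider holomorphic functions on the product of some strip
about the real $x$ axis with some truncated sector about the positive $z$ axis.
Say that such a function has an \emph{expansion of order $j$} if it is the sum
of a polynomial in $z$, with bounded holomorphic coefficients, and a remainder
$O(|z|^j)$. By Cauchy's inequalities on a smaller strip and sector, this
property is preserved by $\D_x$ and $z\D_z$. It is also preserved by
composition with entire functions. So if $\omega$ has an expansion of order
$j$, then so has $L^0\omega$. By \eqref{fuchs}, so has $\D_z\omega$, and thus
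$\omega$ has an expansion of order $j+1$. Starting from $j=0$, we obtain
expansions of all orders. By Cauchy's inequalities again, $\omega$ is
$C^\infty$ on $\RR\times[0,1+r)$.

Lemma~\ref{constraints} now gives \eqref{einstein}. At $z=0$ we have
$\bar g(T,T)=s^2-1<0$. The ratio of the temperatures comes from
Proposition~\ref{ends}.
\end{proof}

%======================================================================
\section{Internal and high frequency estimates}\label{energy}

\subsection{The basic flux identity}

In this subsection $k\ne0$ is real, $q=sk$, and $f$ stands for either $1-z^d$
or $1$. Suppose that $L(k)\omega=0$, that $\omega'$ is bounded near $0$, and
that $\omega(0)\in\CC\be$. Then $\sigma''=0$ and $\sigma=O(z^d)$, so
$\sigma=0$. The next two equations of \eqref{linw} become
\begin{align}
&z^n(z^{-n}U')'+ikc\,\psi'=0,\label{eqa}\\
&z^n(z^{-n}f\psi')'+iq\big(2\psi'-\tfrac nz\psi\big)+(c-1)k^2\psi
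-ik\big(U'-\tfrac nzU\big)=0,\label{eqb}
\end{align}
and as $z\to0$,
\begin{equation}\label{decay}
|\psi|+|z\psi'|=O(z^{d+1}),\qquad |U|+|zU'|=O(z^d).
\end{equation}
If $\psi=U=0$, then $(z\omega_4)''=0$ and $\omega_4(0)=-ds\,\omega_2(0)=0$, so
that $\omega=0$. It is therefore enough to study \eqref{eqa}--\eqref{decay}.

For two pairs $(\psi_j,U_j)$ of functions of real $z$, put
\begin{align*}
W=z^{-n}\Big\{&f(\bar\psi_1\psi_2'-\bar\psi_1'\psi_2)+2iq\,\bar\psi_1\psi_2\\
&-\tfrac1c(\bar U_1U_2'-\bar U_1'U_2)-ik(\bar\psi_1U_2+\bar U_1\psi_2)\Big\}.
\end{align*}
Let $\mathsf a_j$ and $\mathsf b_j$ be the left sides of \eqref{eqa} and
\eqref{eqb} for the $j$th pair. Differentiation gives
\[
z^nW'=\bar\psi_1\mathsf b_2-\bar{\mathsf b}_1\psi_2
-\tfrac1c\big(\bar U_1\mathsf a_2-\bar{\mathsf a}_1U_2\big),
\]
so $W$ is constant for two solutions. One solution is
\begin{equation}\label{gaugemode}
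\psi_0=1-iqz,\qquad U_0=s(1-f+q^2z^2).
\end{equation}
This is checked by substitution, using $ck=2(n-1)sq$, $(c-1)k^2=(n-2)q^2$ and
\[
z^n(z^{-n}f)'=-\frac{n+1-f}z,\qquad
U_0'-\frac nzU_0=s\Big(\frac{1-f}z+(2-n)q^2z\Big).
\]
Let $(\psi,U)$ be a solution satisfying \eqref{decay}. Its pairings with itself
and with $(\psi_0,U_0)$ tend to $0$ as $z\to0$, so they vanish identically:
\begin{gather}
f\im(\bar\psi\psi')+q|\psi|^2-\tfrac1c\im(\bar UU')-k\re(\bar\psi U)=0,
\label{flux}\\
\begin{aligned}
f\big((1+iqz)\psi'-iq\psi\big)&+2iq(1+iqz)\psi\\
&-\tfrac1c(U_0U'-U_0'U)-ik\big((1+iqz)U+U_0\psi\big)=0 .
\end{aligned}\label{first}
\end{gather}

\begin{lem}\label{nomodes}
For real $k\ne0$, the operator $L(k)$ is injective on $X_0$.
\end{lem}

\begin{proof}
Here $f=1-z^d$. At $z=1$ we have $f=0$, $U_0=s(1+q^2)$ and $U_0'=s(d+2q^2)$. So
\eqref{first} reads
\begin{equation}\label{athorizon}
\frac sc(1+q^2)\,U'=iq(1+iq)^2\psi+\Big(\frac sc(d+2q^2)+kq-ik\Big)U
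\qquad\text{at }z=1 .
\end{equation}
It follows that, at $z=1$,
\[
\frac1c\im(\bar UU')=k\re\Big(\frac{1+iq}{1-iq}\,\bar U\psi\Big)
-\frac{k|U|^2}{s(1+q^2)} .
\]
Substituting this in \eqref{flux} gives
\[
0=q|\psi|^2-2k\re\frac{\bar U\psi}{1-iq}+\frac{k|U|^2}{s(1+q^2)}
=q\,\Big|\psi-\frac U{s(1+iq)}\Big|^2 .
\]
Thus $U=s(1+iq)\psi$ at $z=1$. The solution \eqref{gaugemode} satisfies this
relation, and it also satisfies \eqref{athorizon}. Hence, for some
$\lambda\in\CC$, the solution
$(\tilde\psi,\tilde U)=(\psi,U)-\lambda(\psi_0,U_0)$ has
$\tilde\psi=\tilde U=\tilde U'=0$ at $z=1$.

Suppose that the holomorphic function $\tilde\psi$ vanishes at $1$ to a finite
order $j\ge1$, with leading coefficient $\tilde\psi_j$. By \eqref{eqa},
$\tilde U'=O((z-1)^j)$. The coefficient of $(z-1)^{j-1}$ in \eqref{eqb} is then
$j(2iq-dj)\tilde\psi_j\ne0$, a contradiction. So $\tilde\psi=0$, and
$\tilde U=0$ by \eqref{eqa}. Finally $\psi(0)=0$ while $\psi_0(0)=1$, so
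$\lambda=0$.
\end{proof}

The second consequence concerns the model problem at the conformal boundary.
Let $L^\flat$ be the operator \eqref{linomega} with $k=1$ and $f=1$.

\begin{lem}\label{AdS}
Let $L^\flat\omega=0$ on $(0,\infty)$, with $\omega(0)\in\CC\be$ and
$|\omega|+|\omega'|\le Ce^{z/2}$. Then $\omega=0$.
\end{lem}

\begin{proof}
Here $q=s$ and $U_0=s^3z^2$. Define $\Phi$ by
\begin{equation}\label{Phidef}
z\Phi=\psi'+is(1+isz)\psi-iU .
\end{equation}
The identity \eqref{first} says that $zU'-2U=\frac{2(n-1)}s(1+isz)\Phi$.
Differentiating it and using \eqref{eqa}, we get
\begin{equation}\label{PhiA}
U'-2is^2z\psi'=\tfrac2s\big((1+isz)\Phi\big)' .
\end{equation}
Equation \eqref{eqb} can be written
\begin{equation}\label{PhiB}
z\Phi'+(1-n)\Phi=-is\big((1-isz)\psi'+is\psi\big).
\end{equation}
Differentiate \eqref{Phidef}, eliminate $U'$ by \eqref{PhiA}, and then
eliminate $\psi$ and $\psi'$ by \eqref{PhiB}. This gives
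\begin{equation}\label{PhiC}
\psi''=\tfrac{2i}s\Phi'-n\Phi .
\end{equation}
The derivative of \eqref{PhiB} is $z\Phi''+(2-n)\Phi'=-is(1-isz)\psi''$. With
\eqref{PhiC} it becomes
\[
z\Phi''-n\Phi'+2isz\Phi'-ins\Phi-z\Phi=0 .
\]
So $u=e^{isz}\Phi$ satisfies $u''-\frac nzu'=(1-s^2)u$, and $u\to0$ at $0$ by
\eqref{decay}. Hence $u$ is a multiple of
$z^{d/2}I_{d/2}(\sqrt{1-s^2}\,z)$, where $I_{d/2}$ is the modified Bessel
function. Since $\sqrt{1-s^2}>\frac12$, the growth assumption forces $u=0$.
Then $\psi=0$ by \eqref{PhiC} and \eqref{decay}, and $U=0$ by \eqref{Phidef}.
\end{proof}

\subsection{High frequency estimates}

We return to $f=1-z^d$. Let
\[
\pi(z,\lambda)=\lambda\big(f(z)\lambda^2+2is\lambda-1\big).
\]
Let $\cP$ be the closure of the set of pairs $(z,\nu)$, where
$z\in\D\Omega\setminus\{0\}$ and $\nu\in\CC$ is the outward unit normal at $z$.
The shape of $\Omega$ was chosen for the following lemma.

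\begin{lem}\label{nonchar}
One can fix $r$, and then $\delta$, so that
\begin{itemize}
\item[\rm(i)] $\pi(z,\delta)\ne0$ for all $z\in\overline\Omega$;
\item[\rm(ii)] $\pi(z,\delta+t\bar\nu)\ne0$ for all $(z,\nu)\in\cP$ and
$t\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
We first show that the quadratic factor of $\pi$ has no root on the ray
$[0,\infty)\bar\nu$. With $u=1/\lambda$, this means that
\begin{equation}\label{ray}
f(z)\ne u^2-2isu\qquad\text{for }u\in(0,\infty)\nu .
\end{equation}
The boundary has three parts.

To the left of the line $\re z=dr$, we have $|z|\le(d+1)r$ and
$\pi/2\le|\arg\nu|\le\pi/2+\varphi\le2\pi/3$. As $r\to0$, the solutions $u$ of
$f(z)=u^2-2isu$ tend to $is\pm\sqrt{1-s^2}$. Since $s^2\le\frac12$, the
arguments of these two numbers lie in $(0,\pi/4]$ and $[3\pi/4,\pi)$. So
\eqref{ray} holds there for small $r$.

On the horizontal sides $\nu=\pm i$, so $u^2-2isu$ is real. But $f(z)$ is not
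real, because $0<|\arg z^d|\le\pi/2$.

On the right cap, $z=1+r\nu$ with $\re\nu\ge0$. There
$f(z)/\nu=-r(1+z+\dots+z^n)$ has negative real part, while
$(u^2-2isu)/\nu=|u|(u-2is)$ has nonnegative real part. This proves \eqref{ray}.

Since $f\ne0$ on $\D\Omega$ and $\cP$ is compact, the roots of the quadratic
factor stay at a distance from the ray that is bounded below. Take $\delta$
smaller than this bound. Also $\delta+t\bar\nu\ne0$, since $\nu\ne-1$. This
gives (ii), and (i) holds for all small $\delta>0$.
\end{proof}

\begin{prop}\label{highfreq}
There are $k_0$ and $C$ such that
\[
[\omega]_k\le C|L(k)\omega|_k
\]
for all $\omega\in X_0$ and all real $k$ with $|k|\ge k_0$.
\end{prop}

\begin{proof}
By conjugation we may take $k>0$. Put
\[
\cM_k(\omega)=\sup_\Omega\,e^{\delta k(2-\re z)}(1+k|z|)
\big(k|\omega|+|\omega'|\big).
\]
For large $k$ we have
\begin{equation}\label{second}
[\omega]_k\le C\big(\cM_k(\omega)+|L(k)\omega|_k\big).
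\end{equation}
Only $z\omega''$ needs to be estimated. Its coefficient in \eqref{linomega} is
a triangular matrix with diagonal $(1,1,f,1)$. So the equation gives the bound
for $|z-1|\ge r/2$. For $|z-1|\le r/2$, apply Cauchy's inequality to $\omega'$
on a disc of radius $1/k$.

If the proposition fails, there are therefore $k_j\to\infty$ and
$\omega^j\in X_0$ with
\[
\cM_{k_j}(\omega^j)=1,\qquad |L(k_j)\omega^j|_{k_j}\to0,\qquad
[\omega^j]_{k_j}\le C .
\]
Choose $z_j\in\Omega$ at which the quantity defining $\cM_{k_j}(\omega^j)$ is
at least $\frac12$. We pass to subsequences freely.

\smallskip
\emph{Case 1: $k_j|z_j|$ is bounded.} Let
$u_j(\zeta)=k_je^{2\delta k_j}\omega^j(\zeta/k_j)$. Each bounded subset of
$\Sigma$ lies in its domain for large $j$, and
\[
(1+|\zeta|)\big(|u_j|+|u_j'|\big)+|\zeta u_j''|\le Ce^{\delta\re\zeta}.
\]
So $u_j$ and $\zeta u_j'$ are uniformly Lipschitz on bounded subsets of
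$\Sigma$. We may assume that they converge uniformly on such sets, to $u$ and
$\zeta u'$, with $u(0)\in\CC\be$. In the variable $\zeta$, the operator
$L(k_j)$ becomes $L^\flat$ with $f=1$ replaced by $1-k_j^{-d}\zeta^d$. Hence
$L^\flat u_j\to0$ uniformly on bounded sets, and $L^\flat u=0$. By
Lemma~\ref{AdS} and analytic continuation, $u=0$.

The operator $L^\flat-L^0$ involves only $u_j$ and $\zeta u_j'$, with
polynomial coefficients. So $L^0u_j\to0$ uniformly on bounded sets. By
\eqref{fuchs}, the same is true of $u_j'$. Thus
$|u_j|+|u_j'|\to0$ at the points $k_jz_j$, which contradicts the choice of
$z_j$.

\smallskip
\emph{Case 2: $k_j|z_j|\to\infty$.} Let $z_j\to z_*\in\overline\Omega$, and put
\[
u_j(\zeta)=k_j^2z_j\,e^{\delta k_j(2-\re z_j)}\,\omega^j(z_j+\zeta/k_j),
\qquad \zeta\in\Omega_j=k_j(\Omega-z_j).
\]
The vertex of $\Omega_j$ goes to infinity. So the convex sets $\Omega_j$
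converge to a set $\Omega_\infty$ which is either $\CC$ or a half-plane with
outward normal $\nu$, where $(z_*,\nu)\in\cP$. On each bounded part of
$\Omega_j$, for large $j$,
\[
|u_j|+|u_j'|+|u_j''|\le Ce^{\delta\re\zeta},
\]
with $C$ independent of that part. Also $|u_j(0)|+|u_j'(0)|\ge\frac14$ for
large $j$. By the bound on $u_j''$ and convexity, $|u_j|+|u_j'|\ge\frac18$ on
the intersection of $\Omega_j$ with a fixed disc about $0$. Hence $u_j$
converges locally uniformly on $\Omega_\infty$ to a holomorphic function
$u\ne0$, with $|u|\le Ce^{\delta\re\zeta}$.

After rescaling, the terms $\omega'$, $k\omega$ and $\omega_1/z$ of
\eqref{linomega} are $O(1/(k_j|z_j|))$ and disappear in the limit. With
$f_*=f(z_*)$, the components of $u$ thus satisfy
\begin{gather*}
u_1''=0,\qquad u_2''+ic(u_3-u_1)'=0,\\
f_*u_3''+2isu_3'-iu_2'+(c-1)(u_3-u_1)=0,\\
u_4''+c\big(f_*u_1''+2isu_1'-iu_2'+(c-1)(u_3-u_1)\big)=0 .
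\end{gather*}
This system has constant coefficients, and the determinant of its symbol is
$\lambda^5\pi(z_*,\lambda)$. So $u$ is a sum of terms
$P_\lambda(\zeta)e^{\lambda\zeta}$, where $P_\lambda$ is a polynomial and
$\lambda$ runs over the roots of $\pi(z_*,\cdot)$. By B\'ezout's identity, each
term is obtained from $u$ by applying a differential operator with constant
coefficients. By Cauchy's inequalities, each term is therefore
$O(e^{\delta\re\zeta})$ at the points of $\Omega_\infty$ at distance at least
$1$ from the boundary. For a nonzero term, this forces $\lambda=\delta$ if
$\Omega_\infty=\CC$, and $\lambda-\delta\in[0,\infty)\bar\nu$ if
$\Omega_\infty$ is a half-plane. Both are excluded by Lemma~\ref{nonchar}. So
$u=0$, a contradiction.
\end{proof}

%======================================================================
\section{Linearized Chapman--Enskog estimate}\label{linCE}

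We first check that $p$ is the only macroscopic variable.

\begin{lem}\label{zerofreq}
The operator $L(0):X_0\to Y$ has kernel $\CC\be$ and range $\ker\ell$.
\end{lem}

\begin{proof}
Consider the equation $L(0)\omega=h$. The first component determines
$\omega_1$ uniquely, by \eqref{fuchs}. In the same way, the second and fourth
components determine $\omega_2$ and $\omega_4$ once their values at $0$ are
given. These functions have bounded derivatives, and the equations show that
$z\omega_j''$ is bounded.

Since $\omega_3(0)=0$, the third component is equivalent to
\[
\Theta\omega_3=\Gamma:=f^{-1}\int_0^zh_3 .
\]
The function $\Gamma$ is holomorphic at $z=1$ if and only if $\ell h=0$. In
that case $\Gamma'$ is bounded, and the unique bounded solution is
$\omega_3=\int_0^1t^n\Gamma(tz)\,\dd t$. It vanishes at $0$, and $\omega_3'$
and $z\omega_3''$ are bounded. The only remaining freedom is the choice of
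$\omega(0)\in\CC\be$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{macro}]
We use the norm \eqref{H2}. The change of variable $x\to\eps x$ reduces the
statement to the case $\eps=1$. Then
\[
\alpha(x)=\int_0^x\frac{\cosh^2x'}{\cosh^2x}\,h(x')\,\dd x',
\]
and so
\[
e^{|x|/2}|\alpha(x)|\le4\int_\RR e^{-\frac32|x-x'|}\,e^{|x'|/2}|h(x')|\,\dd x' .
\]
Young's inequality bounds $e^{|x|/2}\alpha$ in $L^2$. The derivatives of
$\alpha$ up to order three are then bounded by means of the equation.
\end{proof}

%======================================================================
\section{Existence for the linearized problem}\label{existence}

\begin{proof}[Proof of Proposition~\ref{micro}]
The operator $L(k)-L(0)$ involves only $\omega$ and $z\omega'$, with polynomial
coefficients. These functions are uniformly Lipschitz on $\overline\Omega$ when
$\omega$ ranges over a bounded subset of $X$. By the Arzel\`a--Ascoli theorem,
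$L(k)-L(0)$ is compact. Lemma~\ref{zerofreq} then shows that $L(k):X_0\to Y$ is
Fredholm of index zero for every $k$. By Lemma~\ref{nomodes}, it is invertible
for real $k\ne0$.

To include $k=0$, we take as unknowns the microscopic variable and the
\emph{derivative} of the macroscopic one, as in \cite{MZ}. Define
\[
\tilde L(k):\CC\times X_{\rm mic}\to Y,\qquad
\tilde L(k)(\lambda,\rho)=\lambda\bh+L(k)\rho .
\]
For $k\ne0$, \eqref{CEid} gives
$\tilde L(k)(\lambda,\rho)=L(k)\big(\frac\lambda{ik}\be+\rho\big)$. So
$\tilde L(k)$ is invertible for real $k\ne0$. It is also invertible for $k=0$,
by Lemma~\ref{zerofreq} and $\ell\bh=1$. Its inverse $(\ell(k),R_0(k))$ is
therefore holomorphic near the real axis, and $\ell(0)=\ell$. Put
\[
R(k)h=R_0(k)h+\frac{\ell(k)h-e^{-k^2}\ell h}{ik}\,\be .
\]
This is holomorphic wherever $\tilde L(k)$ is invertible, and
$L(k)R(k)h=h-e^{-k^2}(\ell h)\bh$. By compactness, the required bound holds for
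$|\re k|\le k_0$ and $|\im k|$ small.

For $|\re k|\ge k_0$, Proposition~\ref{highfreq}, \eqref{Lbounds} and a Neumann
series show that $L(k)$ is invertible in a strip of fixed width, with
$[L(k)^{-1}h]_{\re k}\le C|h|_{\re k}$. There
\[
R(k)h=L(k)^{-1}h-\frac{e^{-k^2}}{ik}(\ell h)\,\be ,
\]
and the last term satisfies the same bound because of the Gaussian factor.
\end{proof}

This completes the proof of Theorem~\ref{main}.

%======================================================================
\section{Application to the event horizon}\label{hor}

\begin{proof}[Proof of Theorem~\ref{horizon}]
Fix $r_1\in(0,r/2)$ such that $|f|\le s^2/2$ on $I=[1-r_1,1+r_1]$. By
\eqref{holo}, $w$ and its derivatives of each fixed order are $O(\eps)$ on
$\RR\times I$. Also $F$ is bounded below by a positive constant for
$0\le z\le1-r_1$.

\smallskip
\emph{The null hypersurface.} We have $\bar g^{zz}=F$, $\bar g^{xz}=s-U$ and
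$\bar g^{xx}=e^{-2a}$. So on $\RR\times I$ the covector $\dd z-\Lambda\,\dd x$
is null for
\[
\Lambda=e^{2a}\Big(s-U-\sqrt{(s-U)^2-e^{-2a}F}\Big)
=s-\sqrt{s^2-f}+O(\eps).
\]
For small $\eps$, $\D_z\Lambda$ is bounded above by a negative constant.
Moreover $\Lambda>0$ at $z=1-r_1$, and $\Lambda<0$ at $z=1+r_1$. The equation
$\dd z/\dd x=\Lambda(x,z)$ thus preserves $I$ and contracts it exponentially as
$x$ increases. It follows that exactly one solution $H$ stays in $I$ for all
$x\in\RR$, and that every other solution leaves $I$ as $x$ decreases. The
function $H$ is analytic, and $H=1+O(\eps)$ because $\Lambda(x,1)=O(\eps)$. Any
limit of translates of $H$ as $x\to\pm\infty$ solves the equation for the
limiting brane and stays in $I$. By uniqueness, $H$ tends to the zero in $I$ of
the limit of $F$. The hypersurface $\cH=\{z=H(x)\}$ is null and invariant under
$T$.

\smallskip
\emph{It is the event horizon.} The vector field
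$K=-\bar\nabla z+\Lambda\bar\nabla x$ is null and future directed, and
\[
Kv=1,\qquad Kx=-\sqrt{(s-U)^2-e^{-2a}F}\le-s/2,\qquad Kz=\Lambda\,Kx .
\]
On $\cH$ it equals $-\bar\nabla(z-H(x))$. Hence $z-H(x)$ is strictly increasing
along a future directed timelike curve at any point where that curve meets
$\cH$. No such curve can leave $\{z\ge H(x)\}$.

Conversely, start from a point with $1-r_1\le z<H(x)$. Along the flow of $K$,
$x$ decreases and $\dd z/\dd x=\Lambda$, so we reach $z=1-r_1$. From any point
with $z\le1-r_1$, the future directed null field $\D_v+U\D_\xi-\frac F2\D_z$
reaches $z=0$ in finite time. So the open set $\{z<H(x)\}$ is the past of the
conformal boundary, and $\cH$ is the event horizon.

\smallskip
\emph{Shear.} The fields $T$ and $\D_{y_i}$ are tangent to $\cH$, are mutually
orthogonal, and commute with the generator $K$. They are spacelike on $\cH$,
since $\bar g(T,T)=s^2+O(\eps)$ there. So they diagonalize the null second
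fundamental form $\chi$ of $\cH$ in the metric $g$, with eigenvalues
$K\log|T|_g$ and $K\log|\D_{y_i}|_g$. The shear therefore vanishes exactly at
the critical points of the analytic function
\[
\varrho(x)=\frac{|T|_g}{|\D_{y_1}|_g}
=e^{-b}\big(e^{2a}(s-U)^2-F\big)^{1/2}\Big|_{z=H(x)} .
\]
On the horizon of the brane $\omega^\mu$, the formulas in the proof of
Proposition~\ref{ends} give $F=0$, $e^\psi=\cosh\beta$ and $U=\tanh\beta$.
There $\varrho=s\cosh\beta-\sinh\beta=s-\mu+O(\mu^2)$. Thus
\[
\varrho(+\infty)-\varrho(-\infty)=4\eps/d+O(\eps^2)\ne0 .
\]
So $\varrho$ is not constant, and its critical points form a discrete set. On a
Killing horizon $\chi$ vanishes identically. Hence no open part of $\cH$ is a
Killing horizon.

\smallskip
\emph{Expansion.} Write $\nabla_KK=\kappa K$ on $\cH$. For the brane at rest,
$K=\D_v$ and $\kappa=-f'(1)/2=d/2$ on the horizon. Hence $\kappa=d/2+O(\eps)$,
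and the expansion $\theta=\operatorname{tr}\chi$ is bounded. Since
$\Ric(K,K)=0$, the Raychaudhuri equation is $K\theta=\kappa\theta-|\chi|^2$.
Along a generator, parametrized by $v\in\RR$, its only bounded solution is
\[
\theta(v)=\int_v^\infty\exp\Big(-\int_v^{v'}\kappa\Big)\,|\chi(v')|^2\,\dd v' .
\]
As $x$ is strictly monotone along the generator, $\chi\ne0$ outside a discrete
set of values of $v'$. Therefore $\theta>0$ everywhere.
\end{proof}

%======================================================================
\end{document}
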